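\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}{Observation}

\title{A PTAS for Survivable Network Design in Planar Graphs\\ without Edge Duplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In survivable network design, given pairs of vertices of an edge-weighted graph each ask for a number of edge-disjoint paths, and the task is to buy a lightest subgraph that provides them. We give a randomized polynomial-time approximation scheme (PTAS) for planar graphs and pairwise requirements bounded by any constant. The weights are arbitrary, Steiner vertices are allowed, and each edge may be bought only once. Under this last restriction the best known ratio was 2, even for two-edge-connecting a set of terminals. Our main tool is a polynomial-size family of curves, chosen without knowledge of the optimal solution, that takes the place of a spanner.
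\end{abstract}

\section{Introduction}

Two sites of a network stay connected after any $r-1$ link failures exactly when $r$ edge-disjoint paths join them. An instance of the \emph{survivable network design problem} consists of a multigraph $G$ with non-negative edge weights $w$ and a set of \emph{demands}. A demand is a pair of vertices, called \emph{terminals}, with a positive integer \emph{requirement}. An edge set is \emph{feasible} if it joins every such pair by the required number of edge-disjoint paths, and $\OPT$ is the least weight of a feasible set. We write $k$-SNDP for the problem with requirements at most $k$.

In the terminology of Borradaile and Zheng~\cite{BZ}, this is the \emph{strict} version. The \emph{relaxed} version allows several copies of an edge to be bought, and it reduces to the strict version by giving each edge $k$ parallel copies. A well-studied special case is \emph{$I$-edge connectivity}, where each vertex has a number from a set $I$ and each pair requires the smaller of its two numbers.

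Jain~\cite{Jain} gave a 2-approximation for general graphs. In planar graphs, requirement one admits a PTAS, both for Steiner tree~\cite{BKM} and for Steiner forest~\cite{BHM}. For the relaxed version, Borradaile and Klein~\cite{BK} gave a PTAS for $\{0,1,2\}$-edge connectivity, Borradaile and Zheng~\cite{BZ} for $\{0,1,2,3\}$-edge connectivity, and Demaine, Hajiaghayi and Mohar~\cite{DHM} for the spanning case $I=\{k\}$.

Less is known about the strict version. In the spanning case, Berger and Grigni~\cite{BG} gave a PTAS for $k=2$. Neuwohner, Traub and Zenklusen~\cite{NTZ} recently gave one for every $k$, and one for connectivity augmentation, when the ratio between weights is bounded. Klein, Mathieu and Zhou~\cite{KMZ} treated a non-spanning problem in which the ends of given edges must become two-edge-connected. As noted in~\cite{BZ}, other strict problems with Steiner vertices have had only the guarantees of general graphs. To our knowledge this has remained so, even for $I=\{0,2\}$.

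We give a PTAS for all bounded requirements.

\begin{theorem}\label{thm:main}
For every fixed $k$ and $\epsilon>0$ there is a randomized polynomial-time algorithm that, given a feasible planar instance of strict $k$-SNDP, returns a feasible solution of expected weight at most $(1+\epsilon)\OPT$.
\end{theorem}

By Markov's inequality and repetition, the guarantee can be made to hold with high probability. The rest of the introduction outlines the algorithm and states the property of planar graphs on which it rests.

\subsection{Overview of the PTAS}

The schemes of~\cite{BKM,BK,BZ} follow Klein's framework~\cite{Klein}. They compute a \emph{spanner}, a subgraph of weight $O(\OPT)$ that contains a near-optimal solution. Their analysis moves many parts of the solution onto the same short path, which preserves higher connectivity only if that path can be bought several times.

We work in the whole graph instead. This raises a new difficulty: two subproblems of a dynamic program must never count the same edge towards the same cut. We must therefore divide $G$ itself, along curves that the unknown optimal solution crosses only a constant number of times.

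Throughout, $\delta\le 1/2$ is a small constant with $1/\delta$ an integer. Other constants may depend on $k$ and $\delta$. The algorithm has five steps.

\begin{description}
\item[Step 1:] Reduce to instances that come with a light \emph{connected} feasible subgraph $A$.
\item[Step 2:] Buy a light edge set that splits the instance into independent \emph{slices}. In a slice, no light subgraph can surround much of $A$ by many nested cycles (Section~\ref{sec:slices}).
\item[Step 3:] In every face of $A$, list polynomially many candidate curves (Section~\ref{sec:skeleton}). This is the only randomized step.
\item[Step 4:] Solve every \emph{tile} exactly (Section~\ref{sec:tiles}). A tile is a subproblem inside a face of $A$, bounded by a constant number of candidate curves.
\item[Step 5:] By dynamic programming, find a cheap \emph{blueprint}, that is, an arrangement of tiles together with a subset of $A$ (Section~\ref{sec:dp}).
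\end{description}

Section~\ref{sec:blue} defines two properties of blueprints. A \emph{valid} blueprint yields a feasible solution, and \emph{narrow} blueprints can be searched in polynomial time. Every slice has a \emph{budget} $\alpha$, and the budgets sum to at most $2w(A)$.

\begin{theorem}[Structure Theorem]\label{thm:struct}
For every outcome of Step 3, each slice has a valid narrow blueprint. The expected cost of the cheapest one is at most the optimal value of the slice plus $8\delta\alpha$.
\end{theorem}

\paragraph{Limitations}
The exponent of our running time depends on $k$ and $\epsilon$, whereas the schemes of~\cite{BK,BZ} for the relaxed problem take $O(n\log n)$ time. We do not treat unbounded requirements, vertex connectivity or non-planar graphs.

\subsection{Reduction to dual distances}

Let $G$ be a connected plane graph, and identify each edge with its dual edge. A \emph{dual walk} goes from face to face across edges. For an edge set $Y$, its \emph{$Y$-length} is the number of steps across edges of $Y$. We write $d_Y$ for the resulting distance. Minimal cuts are exactly simple dual cycles, and the edges that a closed dual walk uses an odd number of times form a cut.

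Let $A$ be a connected feasible subgraph, and fix a path in $A$ for each demand. Let $\chi(e)$ be the vector over $\mathbb F_2$, indexed by demands, that records which of these paths contain $e$. The \emph{signature} $\chi(\gamma)$ of a dual walk $\gamma$ is the sum of $\chi$ over its steps (compare~\cite{EN}). Let $\chi_r$ be the restriction of $\chi$ to demands of requirement at least $r$. A cut separates a demand exactly when it meets the demand's path an odd number of times, so Menger's theorem gives the following.

\begin{observation}\label{obs:dual}
$H$ is feasible if and only if $\chi_r(\gamma)=0$ for every $r\le k$ and every closed dual walk $\gamma$ of $H$-length less than $r$. It suffices to check simple cycles.
\end{observation}

A \emph{disc} is a connected plane graph whose outer face is bounded by a simple cycle $C$. Its other edges and faces are \emph{inner}. For an edge $p$ of $C$, let $f_p$ be the inner face incident with $p$. Unless stated otherwise, dual walks in a disc avoid the outer face.

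The next theorem says that any subgraph $H$ can be represented by a much lighter set $S$. Wherever $S$ permits a short crossing of the disc, some curve from a fixed list makes that crossing and meets $H$ only a few times.

\begin{theorem}[Skeleton Theorem]\label{thm:skel}
For fixed $\theta$ and $\delta$ there are a constant $c$ and a randomized polynomial-time algorithm that, given a disc with positive integer weights on its inner edges, lists a family $\mathcal P$ of dual paths with the following property. For every set $H$ of inner edges there are disjoint sets $S$ and $W$ of inner edges, depending on the random choices, such that:
\begin{description}
\item[(a)] $\Ex\, w(S)\le\delta\, w(H)$.
\item[(b)] If $p,q\in C$ and $d_S(f_p,f_q)\le\theta$, then some $f_p$-to-$f_q$ dual path in $S\cup W$ has $S$-length $d_S(f_p,f_q)$.
\item[(c)] Every dual path in $S\cup W$ of $S$-length at most $\theta$ belongs to $\mathcal P$ and has $(H\cup S)$-length less than $c$.
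\end{description}
\end{theorem}

\section{Slices}\label{sec:slices}

\subsection{A connected feasible subgraph}

We use the prize-collecting clustering theorem of Bateni, Hajiaghayi and Marx, in the way they use it for Steiner forest.

\begin{theorem}[\cite{BHM}]\label{thm:pc}
Given an edge-weighted graph and vertex potentials $\phi\ge0$, one can find in polynomial time a subgraph $Z$ of weight at most $2\sum_v\phi(v)$ with the following property. For every subgraph $L$ there is a vertex set $Q$ with $\phi(Q)\le w(L)$ such that any two vertices outside $Q$ that are connected in $L$ are connected in $Z$.
\end{theorem}

\begin{lemma}\label{lem:conn}
To prove Theorem~\ref{thm:main}, it suffices to do the following for every fixed $\delta$. Given a connected plane instance with polynomially bounded positive integer weights and a connected feasible subgraph $A$, find a feasible solution of expected weight at most $\OPT+22\delta\, w(A)$.
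\end{lemma}

\begin{proof}
Compute a 2-approximate solution~\cite{Jain}, of weight $\nu$ say. If $\nu=0$, return it. Otherwise delete the edges heavier than $\nu$, put $\mu=\epsilon\nu/(2|E(G)|)$, and replace $w(e)$ by $\lfloor w(e)/\mu\rfloor+1$. This loses a factor of at most $1+\epsilon$.

Let $A_0$ be a 2-approximate solution for the new weights. Contract each component $K$ of $A_0$ to a vertex of potential $w(K)/\epsilon$, give all other vertices potential zero, and apply Theorem~\ref{thm:pc}. Each component $A_j$ of $A_0\cup Z$ defines an instance on the component of $G$ containing it, with the demands that lie in $A_j$. The subgraph $A_j$ is feasible for this instance, and $\sum_jw(A_j)\le(2+4/\epsilon)\OPT$.

Let $L$ be the image of an optimal solution. The components of $A_0$ that belong to $Q$ weigh at most $\epsilon\OPT$ and satisfy their own demands. The other demands served by any one component of $L$ all belong to a single $A_j$. So the optimal values of the new instances sum to at most $(1+\epsilon)\OPT$. Solve them with $\delta\le\epsilon^2$, return the union of the solutions, and rescale $\epsilon$.
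\end{proof}

\subsection{Barriers}

Put $D=2k/\delta^2$ and $\rho=D+k$. Given a root vertex $s$, the \emph{$Y$-depth} of a face is its $Y$-distance from the faces incident with $s$. A \emph{slice} is a connected plane instance with a connected feasible subgraph $A$, a root $s$ on $A$ and a budget $\alpha\ge w(A)$, such that:
\begin{description}
\item[S1:] Every face has $A$-depth less than $\rho$.
\item[S2:] For every $Y\supseteq A$, the edges of $A$ incident with a face of $Y$-depth at least $D$ weigh at most $\delta(w(Y)+2\alpha)$.
\end{description}

\begin{lemma}\label{lem:slice}
Given an instance as in Lemma~\ref{lem:conn}, one can compute in polynomial time an edge set $E_0$ with $w(E_0)\le6\delta\,w(A)$ and edge-disjoint slices, obtained by contraction, such that:
\begin{itemize}
\item their budgets sum to at most $2w(A)$ and their optimal values sum to at most $\OPT$;
\item $E_0$ together with any feasible solutions of the slices is feasible.
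\end{itemize}
\end{lemma}

We buy bands of nested cycles to confine small cuts, as Neuwohner, Traub and Zenklusen~\cite{NTZ} do in their extension of Baker's technique~\cite{Baker}. We choose the bands innermost first, in the spirit of the reduction to sparse instances in~\cite{BGK}.

\begin{proof}
Let $U$ be a set of faces that is connected in the dual. Define $G_U$ by contracting every edge incident with a face outside $U$, where contracting a loop deletes it. The dual of $G_U$ is the subgraph induced by $U$. The graph $G_U$ inherits the root, the subgraph $A$, and the demands whose ends stay distinct. Its cuts are cuts of $G$, so feasible sets restrict to feasible sets. Our slices will be graphs $G_U$ for disjoint sets $U$, which gives the bound on their optimal values.

Choose any root $s$ on $A$. Let $a(f)$ be the weight of the edges of $A$ incident with the face $f$. These numbers sum to at most $2w(A)$ and are never updated.

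A \emph{barrier} is a map $\varphi$ from faces to $\{0,\dots,2k\}$ that vanishes on the faces incident with $s$ and changes by at most one across each edge. Let $E(\varphi)$ be the set of edges across which it changes. The barrier is \emph{sparse} if
\[
w(E(\varphi))+a(\{0<\varphi<2k\})<\delta\, a(\{\varphi=2k\}).
\]
Let $x_{f,j}\in\{0,1\}$ indicate that $\varphi(f)\ge j$. The constraints on $\varphi$ fix some of these variables and impose implications between others. The left side of the inequality minus the right side is
\[
\sum_j\sum_{e=fg}w(e)\,|x_{f,j}-x_{g,j}|+\sum_f a(f)\bigl(x_{f,1}-(1+\delta)x_{f,2k}\bigr).
\]
So one minimum cut computation finds a sparse barrier if there is one, as in~\cite{Ishikawa}.

\paragraph{Splitting}
Given a sparse barrier, let $O$ be the set of faces reachable from the faces at $s$ through faces with $\varphi<k$. Let $Z$ be the set of other faces adjacent to $O$, so that $\varphi=k$ on $Z$. Call the remaining faces \emph{enclosed}. They include all faces with $\varphi=2k$.

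Let $U$ be a dual component of the enclosed faces. The complement of $U$ is connected and contains the faces at $s$. Hence the edges contracted in $G_U$ form a connected graph containing $s$, and every face of $U$ with a neighbor outside $U$ is incident with the root of $G_U$. Consequently a sparse barrier of $G_U$, extended by zero, is a sparse barrier of the current graph that encloses fewer faces. By repeating this replacement we may assume that no such $G_U$ has a sparse barrier.

Add to $E_0$ the set $E(\varphi)$ and all edges of $A$ incident with a face where $0<\varphi<2k$. A dual cycle through $Z$ either has $k$ edges in $E(\varphi)$ or stays in $\{0<\varphi<2k\}$. In the second case all its edges in $A$ are bought. Either way $E_0$ meets the requirement of this cut. Every other dual cycle lies in $O$ or in one component $U$.

Set the graphs $G_U$ aside as \emph{pieces} and continue with $G_O$. When no sparse barrier remains, the current graph is the last piece. Each purchase costs less than $\delta$ times the $a$-value of the faces removed, so together they cost at most $2\delta\,w(A)$.

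\paragraph{Trimming}
Consider a piece, and let $\alpha$ be the $a$-value of its faces. For an edge set $Y$ and $0\le j<\delta^{-2}$, subtract $2kj$ from the $Y$-depth and truncate the result to $[0,2k]$. This gives barriers $\varphi_j$, none of them sparse. The sets $E(\varphi_j)\subseteq Y$ are disjoint, as are the sets $\{0<\varphi_j<2k\}$. Every $\varphi_j$ equals $2k$ at $Y$-depth at least $D$. Summing over $j$ gives
\begin{equation}\label{eq:deep}
a(\{Y\text{-depth}\ge D\})\le\delta\,(w(Y)+\alpha).
\end{equation}

Add to $E_0$ the edges of $A$ incident with a face of $A$-depth at least $D$. By~\eqref{eq:deep} they weigh at most $2\delta\alpha$. A dual cycle through a face of $A$-depth at least $\rho$ contains $k$ bought edges, or has all its edges in $A$ bought. We may therefore keep only the faces of $A$-depth less than $\rho$. The result is the slice, and it satisfies S1.

For S2, apply~\eqref{eq:deep} to the union of $Y$ with the subgraph $A$ of the untrimmed piece. A dual path that witnesses depth less than $D$ for this union uses only faces that were kept.
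\end{proof}

We normalize each slice without affecting S1, S2 or its optimal value. In every face incident with $s$ we add to $A$ a pendant edge at $s$ of weight zero. Then we subdivide every edge $e$ of $A$ into three edges, of weights $w(e),0,0$. Cutting the sphere open along $A$ now gives one disc for each face of $A$. Its outer cycle has at least three edges, and its inner edges have positive integer weights.

\section{Skeletons}\label{sec:skeleton}

In this section we prove the Skeleton Theorem. We need the following theorem on low-diameter partitions.

\begin{theorem}[\cite{AGMW,Filtser}]\label{thm:ldd}
There is an absolute constant $\beta\ge1$ with the following property. Given a planar graph with positive weights and $\Delta>0$, one can sample in polynomial time a partition of its vertices into clusters, each inducing a subgraph of diameter at most $\Delta$, that cuts every edge $e$ with probability at most $\beta w(e)/\Delta$.
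\end{theorem}

\subsection{Random forests}

Let $R$ be a set of \emph{roots} that meets every component of a graph. An \emph{$R$-forest} is a spanning forest $T$ with exactly one root in each tree. A \emph{branch} is the vertex set of a component of $T-R$, and its \emph{stem} is the edge of $T$ joining it to a root. An edge outside $T$ is \emph{long} if its ends do not lie in a common branch. The \emph{ear} of a long edge consists of that edge and the paths in $T$ from its ends to $R$.

The next lemma adapts the connected zero-extensions of Englert et al.~\cite{EGKRTT}, so that distances are measured inside the forest.

\begin{lemma}\label{lem:forest}
There is an absolute constant $\kappa$ with the following property. In a planar graph with positive integer weights, one can sample an $R$-forest in polynomial time such that, for every edge set $H$, the weights of the ears of the long edges of $H$ have expected sum at most $\kappa\, w(H)$.
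\end{lemma}

\begin{proof}
At first only the roots are \emph{attached}. In round $i=0,1,\dots$, apply Theorem~\ref{thm:ldd} with $\Delta=2^i$ to the subgraph induced by the unattached vertices. If a cluster has an edge of weight at most $2^i$ to a vertex attached before this round, attach the cluster by one such edge and a shortest-path tree of the cluster from that edge. Once $2^i$ exceeds the total weight, use the components as clusters, which ends the process.

Let $t(v)$ be the round in which $v$ is attached, with $t(v)=-1$ for roots. The forest path from $v$ to $R$ has weight less than $2^{t(v)+2}$.

Consider an edge $e=uv$ and let $t=\min\{t(u),t(v)\}$. Both ends are attached by the first round $i>t$ with $2^i\ge w(e)$. So if $e$ is long, its ear weighs $O(w(e)+2^t)$. This is $O(w(e))$ if $u$ or $v$ is a root.

Otherwise let $d\ge1$ be the distance from $\{u,v\}$ to $R$. Both ends are still unattached at the start of round $i$ with probability at most $2\beta d/2^i$. This is trivial if $2^{i-1}<d$. If $2^{i-1}\ge d$, then round $i-1$ must have cut the initial unattached part of a shortest path from $\{u,v\}$ to $R$, and that part weighs at most $d$.

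If $e$ is long and $t=i$, then $d<2^{i+2}$ and round $i$ cuts $e$. Therefore
\[
\Ex\bigl[2^t\cdot\mathbf 1(e\text{ is long})\bigr]\le\sum_{i:\,2^{i+2}>d}2^i\cdot\frac{2\beta d}{2^i}\cdot\frac{\beta w(e)}{2^i}\le16\beta^2w(e).\qedhere
\]
\end{proof}

\subsection{Sectors and the family $\mathcal P$}

Let $\Omega$ be the given disc. A \emph{sector} is a subgraph of $\Omega$ with a set of roots. The only sector of level $0$ consists of all inner edges, with roots $V(C)$. For each sector of level at most $\theta$ we sample a forest by Lemma~\ref{lem:forest}, using fresh randomness.

Sectors of level $i+1$ arise as follows. Let $B$ be a branch of a sector of level $i$ such that $\Omega-B$ is connected, and contract $\Omega-B$ to a vertex $z$. An ordered pair of distinct edges leaving $B$, together with the forest path between their ends in $B$, forms an oriented cycle through $z$. The new sector consists of the edges that have both ends in $B$ and lie strictly to the left of this cycle. Its roots are the vertices of the forest path. The tree of $B$ connects every other vertex of the new sector to a root, within the sector.

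Each sector gives rise to polynomially many sectors of the next level, and the number of levels is constant. A \emph{sector path} is a dual path in the long edges of one sector, provided that those edges form a dual forest. It is determined by the sector and its two ends. Let $\mathcal P$ consist of all dual paths, including trivial ones, obtained by concatenating at most $\theta$ single edges and at most $(\theta+1)(2\theta+1)$ sector paths. This family can be listed in polynomial time.

\subsection{Proof of the Skeleton Theorem}

Fix $H$ and put $\lambda=\lceil\kappa(\theta+1)/\delta\rceil$. We build $S$ and $W$ in stages $i=0,\dots,\theta$. At stage $i$ we have:
\begin{itemize}
\item a connected subgraph $S_i\supseteq C$;
\item edge-disjoint \emph{current} sectors of level $i$, whose roots lie on $S_i$;
\item a $V(S_i)$-forest $T_i$ of $\Omega$, consisting of the forests of the current sectors and of some \emph{retired} branches with their stems;
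\item a set $W_i$ of \emph{walls}, such that the long edges of $T_i$ outside $S_i$ are $W_i\cup N_i$, where $N_i$ is the set of long edges of the current sectors.
\end{itemize}
We start with $S_0=C$, $W_0=\emptyset$ and the sector of level $0$. The graph $S_i\cup T_i$ is connected and spanning, so the remaining edges form a dual forest. Also, $\Omega-B$ is connected for every branch $B$ of $T_i$.

Root each tree of the dual forest $N_i$. Classify the edges of $H\cap N_i$ by the number of edges of $H$ above them, modulo $\lambda$. Let $Z_i$ be the class whose ears have the least total weight. Every dual path in $N_i\setminus Z_i$ has fewer than $2\lambda$ edges of $H$. Define
\[
S_{i+1}=S_i\cup\{\text{ears of the edges of }Z_i\},\qquad W_{i+1}=W_i\cup(N_i\setminus Z_i).
\]

A branch that contains no end of an edge of $Z_i$ is retired. For any other branch $B$, contract $\Omega-B$ to $z$. The part of $S_{i+1}$ inside $B$ is a tree. Each of its leaves is joined to $z$ by the stem or by an edge of $Z_i$, and there are at least two such edges. So every face of the plane graph formed by this tree and these edges is bounded by two edges at $z$ and the tree path between them. Each such face therefore defines a sector of level $i+1$. These sectors become current. They partition the edges inside $B$ that are not in $S_{i+1}$. New branches are subsets of old ones, so walls stay long and the invariants hold at stage $i+1$.

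Finally, let $S=S_{\theta+1}\setminus C$ and $W=W_{\theta+1}$. These sets are disjoint.

Call an inner face \emph{hidden} at stage $i$ if all its vertices lie in one branch of $T_i$, and \emph{exposed} otherwise.

\begin{claim}\label{clm:walls}
If two faces are exposed at stage $i$ and lie in the same face of $S_{i+1}$, then a dual path in $W_{i+1}$ joins them.
\end{claim}

\begin{proof}
The graph $S_i\cup T_i\cup Z_i$ is $S_{i+1}$ with pendant trees attached. So the two faces are joined by a dual path $\gamma$ that avoids this graph. Suppose $\gamma$ uses an edge $e$ with both ends in a branch $B$. The cycle that $e$ forms with $T_i$ lies in $B$, and the connected graph $\Omega-B$ lies outside it. Thus all faces inside the cycle are hidden. But $\gamma$ crosses the cycle exactly once, so one of its ends is hidden, a contradiction. Hence every edge of $\gamma$ is long, and so lies in $W_{i+1}$.
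\end{proof}

\paragraph{Property (a)}
The current sectors of stage $i$ are determined by $H$ and the forests of lower levels, and they are edge-disjoint. By Lemma~\ref{lem:forest}, the stage adds expected weight at most $\kappa w(H)/\lambda$. There are $\theta+1$ stages.

\paragraph{Property (b)}
Let $d_i=d_{S_i}(f_p,f_q)$. Then $0=d_0\le d_1\le\dots\le d_{\theta+1}\le\theta$, so $d_i=d_{i+1}$ for some $i\le\theta$. Take an $f_p$-to-$f_q$ dual path of $S_{i+1}$-length $d_{i+1}$. It has at least $d_i$ edges of $S_i$, so it avoids $S_{i+1}\setminus S_i$.

Cut this path at its edges in $S_i$. Each resulting subpath lies in one face of $S_{i+1}$. Its ends are incident with edges of $S_i$, so they are exposed at stage $i$. By Claim~\ref{clm:walls} we can replace it by a path of walls. This gives a walk, and hence a path, in $S\cup W$ whose $S$-length is at most $d_i\le d_S(f_p,f_q)$.

\paragraph{Property (c)}
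We show by induction that every dual path $\gamma$ in $W_{i+1}$ is a concatenation of at most $2i+1$ sector paths, each with fewer than $2\lambda$ edges of $H$. This is clear for $i=0$.

Let $i\ge1$. The path $\gamma$ lies in one face of $S_i$. Consider the first and last faces on $\gamma$ that are exposed at stage $i-1$. By Claim~\ref{clm:walls} they are joined in $W_i$. As $W_{i+1}$ is a dual forest, the part of $\gamma$ between them lies in $W_i$, and induction applies to it.

Every other edge of $\gamma$ is incident with a face hidden at stage $i-1$. The edges of such a face lie inside one branch of $T_{i-1}$, so none is in $W_i$. Those in $N_i$ all belong to the same sector of level $i$. Hence the remaining prefix and suffix of $\gamma$ are sector paths in $N_i\setminus Z_i$. If $\gamma$ has no exposed face, the same argument shows that it is one such path. This completes the induction.

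A path as in (c) consists of at most $\theta$ edges of $S$ and at most $\theta+1$ paths in $W$. So it belongs to $\mathcal P$, and we may take $c=\theta+1+2\lambda(\theta+1)(2\theta+1)$. The Skeleton Theorem follows.

\section{Correctness of blueprints}\label{sec:blue}

Fix a normalized slice $G$, and set
\[
\theta=2\rho+1,\qquad b=2\theta+2k+2,\qquad m=2b/\delta,\qquad M=2m+2b.
\]
Step 3 of the algorithm computes the family $\mathcal P$ of the Skeleton Theorem in every disc.

\subsection{Rooms, fences and tiles}

Number the edges of the outer cycle of a disc $1,2,\dots$ in cyclic order. We picture them as the vertices of a convex polygon and call them \emph{corners}. Each edge of $A$ gives two corners. Orient the outer cycle cyclically and the inner edges arbitrarily, so that every edge has a tail.

\paragraph{Rooms}
A \emph{dissection} is a set of non-crossing diagonals of the polygon. It divides the polygon into \emph{rooms}, which form a tree under adjacency. A \emph{side} of a room is either a diagonal or an \emph{outer side} $\{p-1,p\}$.

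\paragraph{Fences}
A \emph{fence} for a side partitions the edges of the disc, corners included, into two parts. It also has at most $c$ disjoint dual paths, called \emph{gates}. We allow the following fences.
\begin{itemize}
\item For the outer side $\{p-1,p\}$, one part is $\{p\}$ and the only gate is the face $f_p$. We call it the gate of $p$.
\item For a diagonal $\{p,q\}$, take an $f_p$-to-$f_q$ path $\gamma\in\mathcal P$. With $p$ and $q$ it forms the cut of a vertex set $X$. One part consists of the edges with tail in $X$. The gates are the subpaths left by deleting fewer than $c$ edges from $\gamma$.
\end{itemize}
In both cases, \emph{every inner face incident with both parts lies on a gate}. The fence of a side $\{p,q\}$ splits the corners into the cyclic intervals $(p,q]$ and $(q,p]$. Each gate is given a \emph{height} in $\{0,\dots,k\}$, and it is \emph{active} if its height is less than $k$.

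Let a room have corners $p_1,p_2,\dots$ in cyclic order. The \emph{anchor} of its side $\{p_{i-1},p_i\}$ is $p_i$. As seen from this room, the edges in the same part as the anchor are \emph{behind} the side. Every corner of the disc is behind exactly one side of the room.

\paragraph{Tiles}
A \emph{tile} $\tau$ consists of:
\begin{itemize}
\item at most $M$ consecutive sides of a room, with their fences and heights, such that no edge is behind two of them;
\item a non-empty consecutive subset of these sides, called the \emph{core};
\item a \emph{promise} $\pi_\tau(g,g')\in\{0,\dots,k\}$ for every active gate $g$ of a core side and every gate $g'$ of a side of $\tau$.
\end{itemize}
Let $E_\tau$ be the set of edges that are behind no side of $\tau$. Let $K_\tau$ be the subgraph of the disc's dual formed by $E_\tau$, the gates of $\tau$ and the outer face.

A \emph{filling} of $\tau$ is a set $Y\subseteq E_\tau$ of inner edges, none on a gate of $\tau$, with the following property. In $K_\tau$, every active gate $g$ of a core side has $Y$-distance at least $\pi_\tau(g,g')$ from each gate $g'$, and $Y$-distance at least $k$ from the outer face. The \emph{price} of $\tau$ is the least weight of a filling.

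\paragraph{Blueprints}
A \emph{blueprint} specifies a set of \emph{bought} edges of $A$, a dissection of every disc, and a fence with heights for every side. For every room it also specifies tiles of finite price whose cores partition the sides of the room. Its \emph{cost} is the weight of the bought edges plus the prices of the tiles. Its \emph{solution} is the union of the bought edges and a cheapest filling of each tile. Fillings may overlap, so the solution weighs at most the cost.

The \emph{gate graph} $\Psi$ of a blueprint has the gates as vertices. Each promise $\pi_\tau(g,g')<k$ gives an undirected edge $gg'$ of that length and signature zero. Each $e\in A$ gives an edge between the gates of its two corners, with signature $\chi(e)$. This edge has length $1$ if $e$ is bought and $0$ otherwise. The blueprint is \emph{valid} if:
\begin{description}
\item[V1:] The heights at the ends of each edge of $\Psi$ differ by at most its length, and both gates of every unbought edge of $A$ have height $0$.
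\item[V2:] For every $r\le k$, every closed walk of $\Psi$ of length less than $r$ has $\chi_r=0$.
\end{description}

The \emph{shape} $\Pi$ of a blueprint is the following plane graph. It has a vertex for every edge of $A$, and these are joined according to consecutive corners, forming the medial graph of $A$. Each room contributes a cycle with one vertex per side. The two vertices of a diagonal are joined. The vertex of an outer side $\{p-1,p\}$ is joined to the vertex of the edge of $A$ that gives the corner $p$.

A blueprint is \emph{narrow} if $\Pi$ has treewidth at most $t$, and the signature of every walk of $\Psi$ of length less than $k$ is a sum of at most $t$ vectors $\chi(e)$. The constant $t$ is fixed in Section~\ref{sec:narrow}.

\subsection{Valid blueprints are feasible}

\begin{lemma}\label{lem:sound}
The solution $H'$ of a valid blueprint is feasible.
\end{lemma}

\begin{proof}
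Suppose that a simple dual cycle has $H'$-length less than $r\le k$ and $\chi_r\ne0$. Since $A$ is feasible, the cycle contains an unbought edge of $A$. Starting there, we trace a closed walk in $\Psi$ that uses the same edges of $A$ and is at no point longer than the traversed part of the cycle. This will contradict V2. By V1, every gate reached in this way is active.

An edge of $A$ is traced by the corresponding edge of $\Psi$. Between two such edges, the cycle is a dual path in one disc from $f_p$ to $f_q$, for some corners $p\ne q$. Append $q$ to the edge sequence of this path.

We maintain a face $y$ of the path, the next edge $e$, and a side $\sigma$ such that $y$ is incident with both parts of the fence of $\sigma$. The walk in $\Psi$ has reached the gate $g$ of $\sigma$ that contains $y$. Initially $y=f_p$ and $\sigma=\{p-1,p\}$. If $\sigma$ is an outer side and $e$ is behind it, then $e=q$, the gate of $q$ has been reached, and this path is finished.

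Otherwise there is a room with side $\sigma$ in which $e$ is not behind $\sigma$. Let $\tau$ be the tile of this room with $\sigma$ in its core. Follow the path as long as it uses inner edges of $E_\tau$, arriving at a face $y'$ with next edge $e'$. The edge $e'$ is not a corner in $E_\tau$, because the filling keeps $g$ at distance at least $k$ from the outer face. So $e'$ is behind a side $\sigma'$ of $\tau$.

The face $y'$ is also incident with an edge that is not behind $\sigma'$. If we advanced, the last edge used is one. If we did not, then $\sigma'\ne\sigma$, and an edge at $y$ behind $\sigma$ is one. Hence $y'$ lies on a gate $g'$ of $\sigma'$. By the definition of a filling, $\pi_\tau(g,g')$ is at most the $H'$-length of the part just traversed. We take this edge of $\Psi$ and continue with $y'$, $e'$ and $\sigma'$.

A step that does not advance enters a room by one side and leaves by another. The rooms form a tree, so only finitely many such steps occur in a row, and the process ends.
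\end{proof}

\subsection{Proof of the Structure Theorem}

Let $H$ be an optimal solution of the slice. We turn it into a blueprint in four steps.
\begin{description}
\item[Augment] Add a skeleton in every disc and some light parts of $A$.
\item[Dissect] Obtain the diagonals from a Voronoi partition for the distance $d_S$.
\item[Uncross] Choose nested fences for the diagonals.
\item[Tile] Cover large rooms by tiles whose fillings rarely overlap.
\end{description}

\subsubsection{Augment}

In every disc, apply the Skeleton Theorem to the inner edges of $H$. Let $S$ and $W$ be the unions of the resulting sets. From now on, \emph{depth} means $(A\cup S)$-depth. Let $A_1$ be the set of edges of $A$ incident with a face of depth at least $D$.

In the dual of $G$, delete $H\cup S\cup A_1$ and contract the remaining edges that are not in $A$. Apply Theorem~\ref{thm:ldd} to this planar graph, with unit weights and $\Delta=\beta/\delta$. Some outcome cuts a set $A_2\subseteq A$ with $w(A_2)\le\delta w(A)$. Put
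\[
J=H\cup S\cup A_1\cup A_2 .
\]
This set is feasible because it contains $H$. The bought edges of the blueprint are $J\cap A$.

\begin{claim}\label{clm:sig}
The signature of a dual walk of $G$ of $J$-length less than $k$ is a sum of at most $k(\beta/\delta+1)$ vectors $\chi(e)$.
\end{claim}

\begin{proof}
A dual walk that avoids $J$ stays in one cluster. So its ends are joined by another dual walk that avoids $J$ and uses at most $\beta/\delta$ edges of $A$. By Observation~\ref{obs:dual} with $r=1$, the two walks have the same signature. Apply this to each of the at most $k$ subwalks between edges of $J$.
\end{proof}

Define the height of a face as its $J$-distance in $G$ from the faces incident with unbought edges of $A$, truncated at $k$. Call a corner $p$ \emph{shallow} if $f_p$ has depth less than $\rho$.

\begin{claim}\label{clm:active}
A face of height less than $k$ has $S$-distance less than $k$, within its disc, from $f_p$ for some shallow corner $p$.
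\end{claim}

\begin{proof}
Take a walk that witnesses the height. It starts at a face incident with an unbought edge, so at depth less than $D$. Every step that raises the depth to $D$ or beyond crosses an edge of $S\cup A_1\subseteq J$. So all faces of the walk have depth less than $\rho$. Keep the part of the walk after its last edge of $A$, or the whole walk if it has no such edge.
\end{proof}

\subsubsection{Dissect}

Fix a disc. Its \emph{zone} is the set of inner faces within $S$-distance $\rho$ of $f_p$ for some shallow corner $p$. Group the inner faces into the components of the inner dual minus $S$. Run a breadth-first search on these groups, starting from all groups that contain $f_p$ for a shallow $p$. For each starting group, choose one such $p$ as its \emph{center}.

The search partitions the zone into connected \emph{classes}, one for each center. Every face of the class of a center $z$ is within $S$-distance $\rho$ of $f_z$, and all edges between classes belong to $S$.

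Define a graph $\Gamma$ on the corners. Join two centers if their classes are adjacent. Join every other corner $p$ with $f_p$ in the zone to the center of the class of $f_p$. The following is immediate.

\begin{observation}\label{obs:gamma}
If a dual walk in the zone joins $f_p$ to $f_q$ and has $S$-length $j$, then $p$ and $q$ are at distance at most $j+2$ in $\Gamma$.
\end{observation}

For each edge $pq$ of $\Gamma$ there is an $f_p$-to-$f_q$ dual path inside the one or two classes centered at its ends. Two edges with four distinct ends thus have vertex-disjoint paths, so their ends cannot interleave around the disc. Hence the diagonals among the edges of $\Gamma$ form a dissection. This is the dissection of the blueprint.

\subsubsection{Uncross}

Give capacity $0$ to corners, $1$ to edges of $W$, $|E(G)|$ to edges of $S$, and $\infty$ to all other edges of the disc. For a diagonal $\{p,q\}$, let $I$ be the one of its two intervals that omits corner $1$. Consider the vertex sets that contain the tails of the corners in $I$ and no other vertex of $C$. Among those of least cut capacity, let $X_I$ be a smallest one.

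Any such cut contains $p$, $q$ and an $f_p$-to-$f_q$ dual path, and any such path gives such a cut. We have $d_S(f_p,f_q)\le\theta$. So by property (b) of the Skeleton Theorem, the cut of $X_I$ consists of $p$, $q$ and a path $\gamma$ in $S\cup W$ of $S$-length $d_S(f_p,f_q)$. By property (c), $\gamma$ belongs to $\mathcal P$ and has fewer than $c$ edges of $J$. Deleting these edges gives the gates of a fence. Gates avoid $J$, so all faces of a gate have the same height, which we assign to the gate.

The path $\gamma$ lies in the zone. Indeed, either both $p$ and $q$ are centers and its $S$-length is at most $2\rho+1$, or one is a center and its $S$-length is at most $\rho$.

The intervals $I$ form a laminar family, and so do the sets $X_I$. If $I\subseteq I'$, submodularity of cuts shows that $X_I\cap X_{I'}$ is also a minimizer for $I$, so $X_I\subseteq X_{I'}$. If $I\cap I'=\emptyset$, posimodularity shows the same for $X_I\setminus X_{I'}$, so $X_I\cap X_{I'}=\emptyset$. Let $E_P$ be the set of edges behind no side of the room $P$. We conclude:

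\begin{observation}\label{obs:rooms}
No edge is behind two sides of the same room, and the sets $E_P$ are pairwise disjoint.
\end{observation}

\subsubsection{Tile}

Fix a room $P$. Call an edge of the disc \emph{near} a side $\sigma$ if it is incident with an inner face whose $J$-distance, within the disc, from an active gate of $\sigma$ is less than $k$.

\begin{claim}\label{clm:local}
Let $\sigma$ and $\sigma'$ be distinct sides of $P$. If an edge $e$ is near $\sigma$, and is near $\sigma'$ or behind $\sigma'$, then $\sigma$ and $\sigma'$ are at most $b$ positions apart around $P$.
\end{claim}

\begin{proof}
Let $p$ and $p'$ be the anchors. Follow the fence of $\sigma$ from $f_p$ to the active gate, and continue to a face incident with $e$. This walk has $S$-length less than $\theta+k$. It lies in the zone, by Claim~\ref{clm:active} and because $\rho\ge2k$.

If $e$ is near $\sigma'$, join this walk to the corresponding walk for $\sigma'$, crossing $e$ if necessary. If $e$ is behind $\sigma'$, then the walk meets a gate of $\sigma'$, because $p$ is not behind $\sigma'$. In that case follow the fence of $\sigma'$ from there to $f_{p'}$.

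Either way, a walk in the zone of $S$-length at most $2\theta+2k$ joins $f_p$ to $f_{p'}$. By Observation~\ref{obs:gamma}, $p$ and $p'$ are at distance at most $b$ in the dissected polygon. A shortest path between two corners of a room can be taken along that room, which proves the claim.
\end{proof}

If $P$ has at most $M$ sides, use one tile with all sides in its core. Otherwise divide the sides into consecutive blocks of between $m$ and $2m$ sides, and rotate this division by a uniformly random amount. Each block is the core of a tile that also includes the $b$ preceding and the $b$ following sides. Set $\pi_\tau(g,g')=\min\{k,d_J(g,g')\}$, with the distance taken in the disc. Let $Y_\tau$ be the set of inner edges of $J\cap E_\tau$ that are near a core side of $\tau$.

By Claim~\ref{clm:local}, an edge of $E_\tau$ that is near a core side lies in $E_P$. In particular it is not a corner. Consider a walk in $K_\tau$ that starts at an active gate of a core side. As long as its $Y_\tau$-length is less than $k$, induction shows that this equals its $J$-length and that its next edge is near that side. Here we use that gates avoid $J$. So the walk cannot reach the outer face or break a promise, and $Y_\tau$ is a filling.

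The sides near a given edge lie among $2b+1$ consecutive sides, again by Claim~\ref{clm:local}. A block ends at any given position with probability at most $1/m$. So an edge of $E_P$ belongs to at most $1+2b/m=1+\delta$ of the sets $Y_\tau$ in expectation. Fix the best rotation in each room. Observation~\ref{obs:rooms} gives
\begin{equation}\label{eq:price}
\sum_\tau w(Y_\tau)\le(1+\delta)\,w(J\setminus A).
\end{equation}

\subsubsection{The blueprint is valid and narrow}\label{sec:narrow}

Gates avoid $J$, and promises below $k$ are true $J$-distances. So every walk of $\Psi$ gives a dual walk of $G$ with the same signature, whose $J$-length is the length of the walk. Closed walks give closed walks. Thus V1 follows from the definition of heights and V2 from Observation~\ref{obs:dual}. The condition on signatures follows from Claim~\ref{clm:sig}.

It remains to bound the treewidth of $\Pi$. This graph has one face for each vertex of $A$, one for each room, and one for each corner $p$. The face of $p$ lies between the edges of $\Pi$ that leave the outer sides $\{p-1,p\}$ and $\{p,p+1\}$. Call two faces of $\Pi$ \emph{neighbors} if they share a vertex. The following pairs are neighbors:
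\begin{itemize}
\item the two corners of an edge of $A$, and each of them with each end of that edge;
\item two corners adjacent in $\Gamma$;
\item a room and any of its corners.
\end{itemize}
We show that every face is within $O(\rho)$ such steps of the face of the root $s$. It suffices to treat corners.

Let $p$ be shallow, and take a dual path that witnesses the depth of $f_p$. It starts at $f_q$ for a corner $q$ of a pendant edge at $s$, and it crosses fewer than $\rho$ edges of $A\cup S$. All its faces have depth less than $\rho$. So each part between edges of $A$ starts at a shallow corner and lies in the zone of its disc. Observation~\ref{obs:gamma} gives a total of $O(\rho)$ steps.

Now let $p$ be any corner. By S1, we can go from its disc to a disc incident with $s$ across fewer than $\rho$ edges of $A$. A disc without diagonals is a single room and is traversed in two steps. If we meet a disc with a diagonal, then every room of that disc has a shallow corner, and the previous case applies.

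Hence $\Pi$ is $O(\rho)$-outerplanar and has treewidth $O(\rho)$~\cite{Bodlaender}. We take $t$ to be an integer at least this bound and at least $k(\beta/\delta+1)$.

\subsubsection{Analysis of the cost}

By S2, $w(A_1)\le\delta(w(A)+w(S)+2\alpha)$. We also have $w(H)\le w(A)\le\alpha$. By~\eqref{eq:price}, the cost of the blueprint is at most
\[
w(H\cap A)+w(A_1)+w(A_2)+(1+\delta)\bigl(w(H\setminus A)+w(S)\bigr)\le w(H)+5\delta\alpha+(1+2\delta)w(S).
\]
Since $\Ex\,w(S)\le\delta\alpha$, the expectation is at most $w(H)+8\delta\alpha$, as the Structure Theorem asserts.

\section{Filling a tile}\label{sec:tiles}

In $K_\tau$, contract the gates and the corners. Finding a cheapest filling then becomes an instance of the following problem.

\begin{theorem}\label{thm:tile}
Let $K$ be a planar graph with polynomially bounded non-negative integer weights and a constant number of marked vertices. Given numbers $d(x,y)\le k$ for the marked pairs, one can find in polynomial time a lightest edge set $Y$ with $d_Y(x,y)\ge d(x,y)$ for all marked $x,y$, or report that none exists.
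\end{theorem}

For $k=1$ this is planar multicut with a fixed number of terminals, and as in~\cite{CdV} we bound the topology of a dual solution. For larger $k$ the paths of that solution must also be disjoint. We deal with disjointness first.

\subsection{Disjoint paths with prescribed parities}

We use Kenyon's method for counting loops by homotopy class~\cite{Kenyon}. It rests on two known facts.

First, let $\mathcal K$ be a square matrix whose entries are $2\times2$ blocks, with $\mathcal K_{vu}$ the adjugate of $\mathcal K_{uv}$. Define
\[
\operatorname{Qdet}\mathcal K=\sum_{\text{permutations }\sigma}\operatorname{sgn}(\sigma)\prod_{\text{cycles }(v_1\dots v_j)\text{ of }\sigma}\tfrac12\tr(\mathcal K_{v_1v_2}\cdots\mathcal K_{v_jv_1}).
\]
Then $\operatorname{Qdet}\mathcal K$ is the Pfaffian of $\mathcal Z\mathcal K$, where $\mathcal Z$ is block diagonal with blocks $\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$. This identity is due to Dyson and Mehta; see~\cite[Section 3]{Kenyon}.

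Second, let $\Sigma$ be a compact oriented surface with boundary. A \emph{lamination} $L$ is an isotopy class of finite sets of disjoint non-contractible simple closed curves. Its \emph{trace function} sends a homomorphism $h:\pi_1(\Sigma)\to\mathrm{SL}_2(\mathbb C)$ to $\prod_{\gamma\in L}\tr h(\gamma)$. The trace functions of all laminations are linearly independent (\cite{FG}; see also~\cite[Theorem 1.1]{CM}).

\begin{lemma}\label{lem:link}
Consider a simple plane graph with polynomially bounded positive integer weights. We are given a constant number of vertex pairs $(u_i,v_i)$ and a constant number of curves $\omega_j$. Each curve ends in faces, avoids the vertices, and crosses each edge at most once. One can find in polynomial time lightest vertex-disjoint $u_i$-to-$v_i$ paths such that each path crosses each curve with a prescribed parity, if such paths exist.
\end{lemma}

\begin{proof}
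Cut small holes in the sphere at the ends of the curves and next to every $u_i$ and $v_i$. Join the holes at $u_i$ and $v_i$ by a band, keeping the surface $\Sigma$ orientable. Draw a new two-edge path from $v_i$ to $u_i$ along the band, with unit weights. We now seek lightest disjoint cycles, one for each $i$, where cycle $i$ uses band $i$ and no other band and has the prescribed parities. These conditions are intersection numbers modulo two with arcs that end on the boundary. So they depend only on the lamination formed by the cycles.

Cut $\Sigma$ into a polygon along a constant number of disjoint arcs, with a polynomial number $N$ of crossings with the graph. Assign a variable matrix of $\mathrm{SL}_2$ to each arc. For an oriented edge $uv$, let $h_{uv}$ be the product of these matrices or their inverses, in the order and direction of its crossings. Let $\mathcal K$ have identity blocks on the diagonal, the block $-z^{w(uv)}h_{uv}$ for each oriented edge, and zero blocks elsewhere. Combining the two orientations of each cycle gives
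\[
\operatorname{Qdet}\mathcal K=\sum_{\mathcal F}\ \prod_{\text{single edges }e\in\mathcal F}\bigl(-z^{2w(e)}\bigr)\prod_{\text{cycles }\gamma\in\mathcal F}\bigl(-z^{w(\gamma)}\tr h(\gamma)\bigr),
\]
where $\mathcal F$ ranges over vertex-disjoint families of single edges and cycles.

Contractible cycles have trace $2$. So this sum is a linear combination of trace functions, with uniquely determined coefficients $c_L(z)$. Removing a single edge or a contractible cycle from $\mathcal F$ lowers its degree in $z$ and keeps its lamination. The families of least degree for $L$ therefore contain neither, and they all have the same sign. Hence the least degree in $c_L$ is the least weight of disjoint cycles that form $L$.

To compute the coefficients, note that every lamination that occurs can be drawn with at most $N$ crossings of the arcs and with no strand returning to the side of the polygon it came from. It is then determined by the number of strands between each pair of sides. So we can list polynomially many candidates.

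Write each variable matrix as a product of an upper, a lower and an upper unitriangular matrix. Such products are dense in $\mathrm{SL}_2$, so linear independence is preserved. The Pfaffian and the trace functions become integer polynomials in a constant number of variables, of polynomial degree and bit length. Compute them by interpolation, discard repeated trace functions, and solve a linear system for the $c_L$. This gives the optimal weight. To recover the paths, delete edges one at a time whenever the optimal weight does not change.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tile}}

We may treat the components of $K$ separately. Let $G'$ be the plane dual of $K$, so that the marked vertices become marked faces.

We first make $G'$ subcubic. Replace each vertex of degree above three by $k$ concentric cycles and one spoke for each incident edge, all of weight zero. A spoke starts on the innermost cycle, shares one edge with each other cycle, and continues into the original edge. Suppose all new edges are in $Y$. A dual walk from an old face to the central face has length at least $k$. Any other dual walk projects to a walk between old faces, where crossing a spoke becomes crossing its original edge. So distances truncated at $k$ are unchanged. Conversely, the old dual is a subgraph of the new one. The two instances are therefore equivalent.

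Next, make $G'$ simple by subdividing edges, giving the extra edges weight zero. Finally replace $w(e)$ by $(|E(G')|+1)w(e)+1$. The weights are now positive, and an optimal solution $Y$ is inclusion-minimal and optimal for the old weights.

\begin{claim}
The number of faces of the plane graph $Y$ is bounded by a constant.
\end{claim}

\begin{proof}
Let $Y^*$ be the dual of $Y$. A vertex of $Y^*$ is marked if it contains a marked face. Call a path in $Y^*$ \emph{tight} if it is a shortest path between marked vertices and has at most $k$ edges. By minimality, every edge of $Y^*$ lies on a tight path. In particular $Y^*$ has no loops, so $Y$ has no vertex of degree one.

Suppose $Y^*$ is large. Then many tight paths have the same ends and distinct vertex sets. Apply the sunflower lemma~\cite{ER} to these sets. A common vertex has the same position on all the paths, since they are shortest paths. We obtain vertices $x$ and $y$ at distance at least two that are joined by as many internally disjoint shortest paths as we wish.

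These paths divide the sphere into lenses. Since the number of marked vertices is constant, we can choose a closed lens $\Lambda$ so that every path in $Y^*-\{x,y\}$ from $\Lambda$ to a marked vertex meets more than $k+1$ of the paths. Such a path has more than $k$ edges.

Every edge in $\Lambda$ has an end other than $x$ and $y$. A tight path through this edge must contain $x$ on one side of that end and $y$ on the other. So the edge lies on a shortest $x$-to-$y$ path, and the distances of its ends from $x$ differ by one. Thus the part of $Y^*$ in $\Lambda$ is bipartite, and no vertex of $Y$ inside $\Lambda$ has degree three.

It follows that an edge of $Y$ entering $\Lambda$ continues through vertices of degree two until it leaves. All edges of such a path separate the same two faces of $Y$. Hence the boundary of $\Lambda$ has two parallel edges. This is impossible, since it is a simple cycle of length at least four.
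\end{proof}

By Euler's formula, $Y$ has a bounded number of components and of vertices of degree three. Guess its edges at vertices of degree three, and one edge of each component that is a cycle. The rest of $Y$ consists of a bounded number of vertex-disjoint paths. Fix a dual path $\omega_{xy}$ for every pair of marked faces. Guess the ends of the paths of $Y$ and the parities with which they cross each $\omega_{xy}$. Apply Lemma~\ref{lem:link} to $G'$ without the guessed edges, and let $Y'$ be its output together with the guessed edges.

For the correct guess, $w(Y')\le w(Y)$. We check that $Y'$ is a solution. Let $x,y$ be marked. For $0\le j<d(x,y)$, take the edges that leave the set of faces within $Y$-distance $j$ of $x$. These are $d(x,y)$ edge-disjoint subgraphs of $Y$ with even degrees, each crossing $\omega_{xy}$ an odd number of times. Each is a union of guessed edges and whole paths. Substituting the new paths keeps them edge-disjoint, keeps their degrees even and keeps their parities. Every $x$-to-$y$ dual path crosses each of them, so $d_{Y'}(x,y)\ge d(x,y)$.

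There are polynomially many guesses, and we return the lightest $Y'$ that is a solution. \qed

\section{Dynamic programming over blueprints}\label{sec:dp}

\begin{lemma}\label{lem:dp}
In polynomial time one can find a valid blueprint whose cost is at most that of every valid narrow blueprint.
\end{lemma}

The shape is not known in advance. The dynamic program builds it as a labelled graph of bounded treewidth.

\paragraph{Labels}
The vertex of an edge $e\in A$ is labelled by $e$, by whether $e$ is bought, and by the heights of its two gates. The vertex of a side $\sigma$ in a room is labelled by its disc and a \emph{window}. The window lists $\sigma$ and the $M$ sides before and after it, wrapping around if the room is small. For each listed side it gives the interval behind it, the fence, the heights, and the tile that has it in its core.

We admit a window only if its intervals are consecutive, it shows at least three distinct sides, and the tile of $\sigma$ agrees with it. Agreement means that the sides of that tile appear consecutively around $\sigma$ with the same fences and heights, and that all its core sides name the same tile. We also admit only labels whose own edges of $\Psi$ satisfy V1.

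There are polynomially many labels, and all prices are computed by Theorem~\ref{thm:tile}. The weight of a bought edge is charged to its vertex. The price of a tile is charged to one designated core side.

Each label prescribes a constant number of \emph{slots}, one for each incidence with an edge of $\Pi$. An edge may join two slots only if the labels match in one of the following ways:
\begin{itemize}
\item the two windows are shifts of each other by one position;
\item they describe the same diagonal, fence and heights, with complementary intervals;
\item they describe an outer side and its edge of $A$, with the same height;
\item they describe the edges of $A$ at two consecutive corners.
\end{itemize}
Call a side of a room \emph{leading} if corner $1$ is behind it.

\begin{claim}\label{clm:encode}
Suppose that all slots of a labelled graph are matched, that exactly $|E(A)|$ vertices are labelled by edges of $A$, and that every cycle of shifted windows has exactly one leading side. Then the graph is the shape of a blueprint that satisfies V1.
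\end{claim}

\begin{proof}
The medial graph of $A$ is connected, so every edge of $A$ occurs as a label. By the count, each occurs exactly once. Each cycle of windows winds once around the corners of its disc, so it describes a room.

Each matched diagonal is leading in exactly one of its two rooms. Passing from a room through its leading side to the next room strictly shrinks the interval behind the leading side. This process ends at the outer side of corner $1$, which occurs once. So the rooms of a disc form a single tree, glued along diagonals, and hence a dissection. The conditions on windows make the cores partition each room.
\end{proof}

To keep track of $\Psi$, let every vertex hold a copy of each gate in its label. Join copies of the same gate at adjacent vertices by edges of length and signature zero. Put each promise edge at the vertex of its core side, and the edge for $e\in A$ at the vertex of $e$. Contracting the edges between copies gives $\Psi$.

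\paragraph{The table}
A graph of treewidth at most $t$ can be built from partial graphs with at most $t+1$ boundary vertices by four operations. These are adding a vertex, adding an edge between boundary vertices, removing a vertex from the boundary, and gluing two partial graphs along their common boundary. A shape needs $O(|E(A)|)$ operations. The \emph{state} of a labelled partial graph records:
\begin{enumerate}
\item the labels and the used slots of its boundary vertices;
\item for each unfinished cycle of windows, its two ends and whether a leading side on it has left the boundary;
\item the number of vertices labelled by edges of $A$, and the number of operations used;
\item for gate copies $u,v$ at boundary vertices and $0\le j<r\le k$, the set of values of $\chi_r$ on $u$-to-$v$ walks of length at most $j$.
\end{enumerate}
A set in item 4 is stored as ``empty'', as its single element, or as ``more than one''. We keep only states in which every single element is the restriction of a sum of at most $t$ vectors $\chi(e)$, and every set with $u=v$ equals $\{0\}$. There are polynomially many such states.

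The table stores a cheapest partial graph for each state, and it is filled in order of the number of operations. A vertex may leave the boundary only when all its slots are used, and its cost is counted at that moment. A cycle of windows may be closed only if it has exactly one leading side.

The state after an operation is determined by the states before it. This is clear for items 1--3. For item 4, every walk between boundary copies is a concatenation of new edges and of such walks in the operands. Unions and sumsets are well defined on the three stored forms, because the sumset of two non-empty sets is a singleton exactly when both are. So we obtain the new entries by combining entries until nothing changes.

\paragraph{Correctness}
We output the cheapest entry with empty boundary and exactly $|E(A)|$ vertices labelled by edges of $A$. By Claim~\ref{clm:encode} it is a blueprint that satisfies V1. Every closed walk is completed by some operation, and at that moment it passes through a boundary copy. So the condition on entries with $u=v$ gives V2.

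Conversely, consider any construction of the shape of a valid narrow blueprint. Walks in its partial graphs are walks in $\Psi$, so none of its states is discarded. This proves Lemma~\ref{lem:dp}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take an instance as in Lemma~\ref{lem:conn} and apply Lemma~\ref{lem:slice}. In every slice, sample the families $\mathcal P$ and apply Lemma~\ref{lem:dp}. Return the union of $E_0$ and the solutions of the blueprints. It is feasible by Lemmas~\ref{lem:slice} and~\ref{lem:sound}. By the Structure Theorem, its expected weight is at most
\[
6\delta\,w(A)+\OPT+8\delta\cdot2w(A)=\OPT+22\delta\,w(A),
\]
as Lemma~\ref{lem:conn} requires.
\end{proof}

\end{document}
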